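# Charting the Tamed Chase: The Data Complexity of Every Guarded and Weakly Guarded Query

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a fixed query and fixed tuple-generating dependencies (TGDs), query answering is PTIME-complete in the worst case for guarded TGDs, and EXPTIME-complete for weakly guarded sets. This paper determines what individual queries can cost. Weakly guarded sets are universal: they define exactly the homomorphism-closed queries in EXPTIME, with no order, negation or constants. Guarded TGDs are rigid: in any arity, and even for frontier-guarded TGDs, every query is in L, NL-complete or PTIME-complete. In the first two cases it can be rewritten in linear Datalog, and an algorithm finds the case that applies.

## 1 Introduction

This paper is about the cost of answering one fixed query under one fixed set of TGDs. Calì, Gottlob and Kifer [10] showed that guards make query answering decidable even when the chase is infinite, and they found its worst-case complexity. An application, however, comes with a particular ontology and a particular query. One wants to know which queries can be expressed at all, what a given one costs, and whether linear recursion suffices to evaluate it.

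Partial answers are known. Weakly guarded rules capture EXPTIME if the database supplies an order and negative information, or if the rules may use stratified negation [20]. Individual queries have been classified for the description logic EL [25], which has binary predicates and no inverse roles. With inverse roles, recent work gives sufficient conditions for evaluation in NL [1, 11].

In Section 3, we characterize the queries definable by weakly guarded sets. Such a query must be closed under homomorphisms and must lie in EXPTIME. We show that these two conditions are also sufficient.

In Section 4, we turn to guarded and frontier-guarded TGDs. We associate finitely many constraint satisfaction problems with each query, and show that their lower bounds transfer to it. The difficulty is that guards overlap in several elements and queries have cycles, so an instance of such a problem need not describe any database.

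In Section 5, we prove the matching upper bound: either Horn satisfiability can be encoded, or refutations of bounded pathwidth suffice. Section 6 derives the classification and some applications. Figure 1 summarizes the results.

| Fixed rules | Worst case [10] | Individual queries |
|---|---|---|
| guarded | PTIME-complete | in L, NL-complete or PTIME-complete; the case is computable |
| weakly guarded | EXPTIME-complete | exactly the homomorphism-closed queries in EXPTIME |

*Figure 1: Summary of results.*

## 2 Preliminaries

### 2.1 Databases and Queries

A *database* is a finite set of facts over a schema 𝒮 of predicates of positive arity. A *query* is an isomorphism-closed class of databases. It is *closed under homomorphisms* if it contains D′ whenever it contains D and some map on constants sends D into D′.

A set Σ of TGDs and a Boolean conjunctive query (BCQ) Q *define* the query {D : D ∪ Σ ⊨ Q}. Both Σ and Q are free of constants and may use predicates outside 𝒮. Every query so defined is closed under homomorphisms. We disregard the trivial query that contains all databases, so none of our queries contains the empty one.

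Complexity is measured in the size of D, and hardness refers to logspace many-one reductions. We write [n] for {1,…,n}.

### 2.2 Guardedness and Datalog

A TGD is *guarded* if one body atom contains all body variables. It is *frontier-guarded* [2] if one body atom contains all variables shared by body and head.

The *affected* positions of Σ form the least set containing the head positions of existential variables, and the head positions of variables whose body occurrences are all affected. The set Σ is *weakly guarded* if, in each rule, one body atom contains all variables whose body occurrences are all affected.

A Datalog program has no existential variables and has a nullary goal. It is *linear* if each body has at most one atom with a derived predicate. Linear programs can be evaluated in NL.

**Fact 1** [10]. *D ∪ Σ ⊨ Q iff the oblivious chase of D satisfies Q. For fixed weakly guarded Σ and fixed Q, this is decidable in EXPTIME.*

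**Fact 2** [3]. *From frontier-guarded TGDs and a BCQ one can compute a frontier-guarded Datalog program that defines the same query.*

### 2.3 Templates

For a finite relational structure 𝔸, the problem CSP(𝔸) asks whether a given structure maps homomorphically to 𝔸. The structure 𝔸 is a *core* if all its endomorphisms are bijective.

A *polymorphism* is an operation f preserving the relations of 𝔸. It is *idempotent* if f(x,…,x) = x, and *totally symmetric* if its value depends only on the set of its arguments. A relation is *invariant* if all idempotent polymorphisms preserve it. Singletons are invariant, and invariance is preserved by conjunction and projection.

**Fact 3** [9, 24]. *If 𝔸 is a core, the CSP of finitely many invariant relations reduces in logspace to CSP(𝔸).*

**Fact 4** [14]. *Suppose that every no-instance of CSP(𝔸) receives a homomorphism from a no-instance of pathwidth at most some constant. Then the complement of CSP(𝔸) is definable in linear Datalog.*

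A *Hagemann–Mitschke chain* is a sequence of ternary polymorphisms p₀,…,pₙ with p₀(x,y,z) = x, pₙ(x,y,z) = z and pᵢ(x,x,y) = pᵢ₊₁(x,y,y).

**Fact 5.** *Let 𝔸 be a core such that the complement of CSP(𝔸) is definable in linear Datalog. If 𝔸 has a Hagemann–Mitschke chain, then CSP(𝔸) is in L* [16, 22]. *Otherwise it is NL-hard* ([21, Theorem 9.14] *and* [24, Theorem 4.1]).

## 3 Weakly Guarded TGDs: Expressive Power

**Theorem 3.1.** *A query is defined by a weakly guarded set of TGDs and a BCQ if and only if it is closed under homomorphisms and belongs to EXPTIME.*

The "only if" direction follows from Fact 1. For the converse, fix such a query 𝒬. Simulating a machine requires a list of constants without repetitions and a complete input. Rules can test neither that two constants differ nor that a fact is absent. We let universal branching settle both questions, and closure under homomorphisms makes false answers harmless.

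A *testing machine* is an alternating Turing machine that starts on the first cell of a blank tape. The cells are indexed by [m]ᵏ in lexicographic order, and a branch that leaves the tape does not accept. The machine sees a database B over [m] only through special halting states:

- for each r-ary R ∈ 𝒮, a state that accepts iff the first r coordinates of the head position form an R-fact of B;
- a state that accepts iff the head is on the last cell.

**Lemma 3.2.** *For some k there is a testing machine that, for all m ≥ 1 and all B over [m], accepts iff B ∈ 𝒬.*

*Proof.* The machine guesses the last cell, verifies the guess on a universal side branch, and computes m. It then universally writes a database B′ over [m] on its tape. Finally it chooses existentially between two actions. It may test a fact that is absent from B′. Or it may run on B′ an alternating polynomial-space algorithm for 𝒬, which exists because APSPACE = EXPTIME [13].

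The machine accepts iff every B′ ⊇ B is in 𝒬, that is, iff B ∈ 𝒬. For large k, the tape is long enough whenever m ≥ 2. The case m = 1 is handled by the finite control. ∎

*Proof of Theorem 3.1.* Take the machine of the lemma, with exactly two transitions for each universal state and symbol. Below, V and W range over nulls, and X and Y range over constants. A head with several atoms abbreviates several rules.

**Lists.** A null represents a list of constants. A constant X is either appended to the list (`new`) or identified with a listed constant Y (`old`). The atom rep(V,X,Y) says that Y represents X, so rep(V,Y,Y) says that Y is listed.

```
R(X1,…,Xr) → dom(Xi)                          for R in 𝒮
dom(X) → ∃W root(X,W)
list(V), dom(X) → ∃W new(V,X,W)
list(V), dom(X), rep(V,Y,Y) → ∃W old(V,X,Y,W)
root(X,W) → list(W), first(W,X), last(W,X), rep(W,X,X)
new(V,X,W), last(V,Y) →
     list(W), child(V,W), succ(W,Y,X), last(W,X), rep(W,X,X)
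old(V,X,Y,W) → list(W), same(V,W), rep(W,X,Y)
same(V,W), last(V,Y) → child(V,W), last(W,Y)
child(V,W), p(V,X̄) → p(W,X̄)                   for p = first, succ, rep
```

Further rules, whose only null variable is V, define the lexicographic successor next(V,X̄,Ȳ) on k-tuples of listed constants. They also define neq(V,X̄,Ȳ) as the symmetric closure of its transitive closure.

**The machine.** Let s₀ be the initial state. The rules that mention τ are repeated for each transition τ from state s and symbol a to state s′ and symbol a′, and for each tape symbol b.

```
list(V) → ∃W start(V,W)
start(V,W), first(V,X) → same(V,W), state_s0(W), head(W,X,…,X)
start(V,W), rep(V,X1,X1), …, rep(V,Xk,Xk) → cell_blank(W,X̄)
state_s(V), head(V,X̄), cell_a(V,X̄) → ∃W step_τ(V,X̄,W)
step_τ(V,X̄,W) → same(V,W), state_s'(W), cell_a'(W,X̄)
step_τ(V,X̄,W), neq(V,X̄,Ȳ), cell_b(V,Ȳ) → cell_b(W,Ȳ)
step_τ(V,X̄,W), next(V,X̄,Ȳ) → head(W,Ȳ)        if τ moves right
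step_τ(V,X̄,W), win(W) → done_τ(V)
```

The other head moves are analogous. We derive win(V) from each of the following:

- done_τ(V), if τ leaves an existential state;
- done_τ(V) and done_τ′(V), if these are the two transitions of a universal state and symbol;
- state_s(V) and head(V,Ȳ), if s is accepting;
- the same atoms with last(V,Y₁),…,last(V,Yₖ), if s is the test for the last cell;
- the same atoms with R(X₁,…,Xᵣ) and rep(V,Xᵢ,Yᵢ) for i ≤ r, if s is the test for R.

**Acceptance.** The BCQ is the atom `goal`.

```
start(V,W), win(W) → win(V)
old(V,X,Y,W), win(W), first(V,Y) → ok(V,X,Y)
old(V,X,Y,W), win(W), succ(V,Y',Y), ok(V,X,Y') → ok(V,X,Y)
new(V,X,W), win(W), last(V,Y), ok(V,X,Y) → win(V)
root(X,W), win(W) → goal
```

Only positions holding V or W are affected. Any body containing both variables has them in one atom. The set is therefore weakly guarded.

**Correctness.** The nulls of the chase form a forest. Only win, ok and done depend on the descendants of a node. Call a list node v *regular* if no constant is appended twice on the path to v, counting the initial constant. Then first, succ and last describe a list y₁,…,yₘ of distinct constants. Let B_v contain R(i₁,…,iᵣ) whenever D has a fact R(x₁,…,xᵣ) with each xⱼ represented at v by the iⱼ-th listed constant.

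The subtree below the start child of v is the computation tree of the machine on B_v. Hence a regular list node v receives win exactly when B_v ∈ 𝒬, or when, for some constant x, its new child and all its old children for x have received win.

Suppose D ∈ 𝒬, and enumerate its constants as x₁,…,xₙ. Consider the nodes reached from the root for x₁ by treating x₂, x₃, … once each, in order. All are regular. After xₙ, the relation rep gives a homomorphism from D to B_v, so B_v ∈ 𝒬. By backward induction all these nodes win, and the goal is derived.

Suppose D ∉ 𝒬. Call a list node *honest* if, along its path, each constant is appended when it is not yet listed and is identified with itself otherwise. An honest node v is regular. Moreover B_v is isomorphic to a subset of D, so B_v ∉ 𝒬. For every x, the node v has an honest child for x. Thus no honest node can be the first to win. All roots are honest, so the goal is not derived. ∎

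## 4 Guarded TGDs: Lower Bounds

Fix a query 𝒬 defined by frontier-guarded TGDs, and let Π be a program for it as in Fact 2. Let k bound all arities and the number of variables in each rule of Π. We call the elements of [k] *slots*.

A *description* is a finite structure with reflexive, symmetric relations E₁,…,Eₖ and a unary relation for each 𝒮-atom α over the variables x₁,…,xₖ. A node in that unary relation has the *label* α.

The description I(D) of a database D has the k-tuples of constants of D as nodes. A tuple has label α if it satisfies α. Two tuples are related by Eⱼ if they agree outside slot j. This description is connected.

**Theorem 4.1.** *One can compute finite cores 𝔸₁,…,𝔸_q, each with idempotent totally symmetric polymorphisms of all arities, such that:*

*(a) D ∈ 𝒬 iff I(D) maps to none of the 𝔸ᵢ;*

*(b) the complement of each CSP(𝔸ᵢ) reduces in logspace to 𝒬.*

### 4.1 From Databases to Templates

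In this section a *tree* has edges coloured by slots and nodes labelled by sets of atoms. A homomorphism to a description preserves labels and sends edges of colour j to Eⱼ.

A tree t gives a set of facts ρ(t). Each node w holds one element in each slot, and the two ends of an edge of colour j share their elements outside slot j. A label α of w contributes the fact α[w], obtained by substituting the elements of w. A finite tree t is *bad* if Π derives its goal from ρ(t).

**Lemma 4.2.** *D ∈ 𝒬 iff some bad tree maps to I(D).*

*Proof.* A homomorphism from t to I(D) induces one from ρ(t) to D. This proves "if".

For the converse we use induction on derivations. Let φ be a fact in D or derived from D. Let the tuple b̄ hold the distinct constants of φ in a set X of slots, one slot each. We claim that some rooted tree t maps to I(D), with its root at b̄, such that ρ(t) entails the copy of φ in the slots X of the root.

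For φ ∈ D, a single labelled node suffices. Otherwise, the last rule application uses at most k constants. Change the slots outside X, one edge at a time, until each of these constants has its own slot. At the node reached, attach the trees for the body facts. Applying the claim to the goal completes the proof. ∎

Every fact derived from ρ(t) lies within one node, because Π is frontier-guarded. An interpretation of the derived predicates can thus be coded by sets of nodes, and badness is definable in monadic second-order logic on t.

Call rooted trees t and t′ *equivalent* if, for every rooted tree s, gluing t and s at their roots gives a bad tree exactly when gluing t′ and s does. There are finitely many classes, and they can be computed [29]. Equivalence is respected by gluing, and by the operation eⱼ that adds a new root along an edge of colour j.

Define a description 𝔹 as follows. Its nodes are the sets σ of classes that contain the unlabelled one-node tree, are closed under gluing and under all eⱼ, and contain no bad tree. The node σ has label α if it contains the one-node tree labelled α. The pair (σ,σ′) is in Eⱼ if eⱼ(σ) ⊆ σ′ and eⱼ(σ′) ⊆ σ.

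**Lemma 4.3.** *A description I maps to 𝔹 iff no bad tree maps to I.*

*Proof.* If no bad tree maps to I, send each node u to the set of classes of trees that map to I with root at u. This is a homomorphism to 𝔹. Conversely, if a tree maps to 𝔹 with root at σ, induction on the tree shows that its class lies in σ. So it is not bad. ∎

Let r be a retraction of 𝔹 onto its core, and let 𝔸₁,…,𝔸_q be the connected components of that core. Each is a core, and none maps to another. Part (a) of the theorem follows from the two lemmas.

Intersection is a polymorphism of 𝔹. Hence r(σ₁ ∩ … ∩ σₙ) is an idempotent totally symmetric polymorphism of the core. It preserves each component, since the Eⱼ are reflexive and we can move one argument at a time along edges.

### 4.2 From Templates to Databases

Part (b) rests on the following lemma.

**Lemma 4.4.** *From a connected description I one can compute in logspace a database D(I) such that D(I) ∈ 𝒬 iff some bad tree maps to I.*

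Let n be |I| times the number of classes. A smallest bad tree mapping to I has depth at most n. Otherwise two nodes on one branch would have the same image and equivalent subtrees, and we could cut out the part between them. For X ⊆ [k], write u ∼_X v if some walk from u to v in I uses no colour in X.

We define *d-names* and *d-bags* together, by induction on d.

- A d-name is a tuple y = (τ,i,v,p) with a *time* τ ∈ [n+k], a slot i and a node v of I. If d = 0, then p is void. Otherwise p = (pⱼ) is indexed by some slots other than i, and (v,p) is a (d−1)-bag.
- For d > 0, the *truncation* y↓ is the (d−1)-name obtained by truncating every pⱼ, or by dropping p if d = 1.
- A d-bag is a pair (u,(yⱼ)_{j∈X}), where u is a node and yⱼ is a d-name with slot j. The times of the yⱼ must be distinct. Moreover, for every nonempty X′ ⊆ X, let yᵢ = (τ,i,v,p) be the latest name indexed by X′. We require that u ∼_{X′} v and, if d > 0, that pⱼ = yⱼ↓ for all j ∈ X′∖{i}.

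Restrictions and truncations of bags are bags. Let D(I) consist of the facts α(y₁,…,yₖ), where (u,(y₁,…,yₖ)) is a k-bag and α is a label of u. A k-name consists of boundedly many times, slots and nodes. Undirected reachability is in L [26], so D(I) is computable in logspace.

Let 𝒰 be the infinite tree of all walks in I from a fixed node. Each of its nodes lies *over* the endpoint of its walk and has the labels of that endpoint.

**Lemma 4.5.** *Given d-bags that involve at most d names in all, there is a map g from these names to elements of ρ(𝒰) with the following property. For each given bag (u,(yⱼ)_{j∈X}), some node over u holds g(yⱼ) in slot j for all j ∈ X.*

*Proof.* We use induction on the number of names. With no names, the claim holds because I is connected.

Otherwise choose a name y = (τ,i,v,p) of maximal time. Let Z be the set of slots other than i that occur in bags containing y. Delete these bags, truncate the others, and add the (d−1)-bag (v,(pⱼ)_{j∈Z}). Every remaining name is the truncation of an old name other than y. Induction gives a map g′, and a node w over v for the added bag.

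Let g(y) be the element in slot i of w, and put g(z) = g′(z↓) for z ≠ y. If (u,(yⱼ)_{j∈X}) is a deleted bag, then w holds g(yⱼ) in slot j for every j ∈ X. Since v ∼_X u, we can walk from w to a node over u without changing these slots. ∎

*Proof of Lemma 4.4.* **Completeness.** Let a bad tree t of depth at most n map to I. The root element in slot j has time j, and its *parents* are the root elements in smaller slots. An element introduced at depth δ ≥ 1 has time k+δ, and its parents are the other elements of the node where it is introduced.

The d-name of an element records its time, its slot, the image of that node, and the (d−1)-names of its parents. Among any elements of one node, the latest has all the others as parents, and their slots have not changed since it was introduced. By induction on d, every node of t therefore yields a d-bag. So ρ(t) maps to D(I), and D(I) ∈ 𝒬.

**Soundness.** Suppose no bad tree maps to I. Then the least model 𝓜 of Π over ρ(𝒰) omits the goal. For an atom β over the slots, say that u *has* β if β[w] holds in 𝓜 for a node w over u. The choice of w is irrelevant, since an endomorphism of 𝒰 over I takes any such node to any other.

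Expand D(I) by β(y₁,…,yₖ) for every k-bag (u,(y₁,…,yₖ)) such that u has β. Interpret nullary atoms as in 𝓜. We check that the expansion satisfies Π.

A match of a rule body involves at most k names. Each of its atoms of positive arity comes from a bag, which we restrict to the slots used by that atom. Lemma 4.5 maps the match into 𝓜, where the head must hold. A head of positive arity uses only names of the guard atom. So the node u of the guard's bag has the corresponding atom, and the head belongs to the expansion.

Thus D(I) has a model of Π without the goal. ∎

*Proof of Theorem 4.1(b).* Given an instance J of CSP(𝔸ᵢ), take its disjoint union with 𝔸ᵢ. Join each node of J to a fixed node of 𝔸ᵢ by a fresh path whose colours are 1,…,k repeated |𝔸ᵢ| times. Let I be the reflexive, symmetric closure of the result.

Any two nodes of 𝔸ᵢ are joined by a walk with that colour sequence. Also, I is connected and 𝔸ᵢ maps to no other component. Hence I maps to 𝔹 iff J maps to 𝔸ᵢ. Lemmas 4.3 and 4.4 now give the reduction. ∎

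## 5 Guarded TGDs: Upper Bounds

Fix a finite structure 𝔸, with universe A, that has idempotent totally symmetric polymorphisms of all arities. In this section all relations are invariant, and a *domain* is a unary invariant relation.

A ternary relation R is *sound* for a domain Y if (x,y,z) ∈ R and y,z ∈ Y imply x ∈ Y. A *Horn gadget* consists of a domain Y, elements u ∈ Y and e ∉ Y, and a relation H that is sound for Y and contains every triple over {u,e} other than (e,u,u).

The goal of the section is the following theorem.

**Theorem 5.1.** *If 𝔸 has no Horn gadget, then the complement of CSP(𝔸) is definable in linear Datalog.*

This is the tree-duality case of the linear Datalog conjecture [14, 24]. It serves here only as a tool. We know of no published proof to cite, so we give a complete one. From now on, 𝔸 has no Horn gadget.

### 5.1 Types and Gates

**Lemma 5.2.** *No relation R that is sound for a domain Y contains (a,a,a), (c,c,a) and (c,a,c), where a ∈ Y and c ∉ Y.*

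*Proof.* Suppose R does. Call (u,e) a *good pair* if u ∈ Y, e ∉ Y, and R contains (u,u,u), (e,e,u), (e,u,e) and (e,e,e).

Take a ternary idempotent totally symmetric polymorphism f and put c′ = f(a,c,c). Applying f to the given triples yields (c′,c′,a), (c′,a,c′), (c′,c′,c′) and (c,c′,c′). The last triple shows that c′ ∉ Y. So (a,c′) is good.

Choose a good pair (a,e) that minimizes the set B of values p(a,e), where p ranges over the binary idempotent polymorphisms. Restrict R to B³. Let b = p(a,e). If b ∉ Y, then (a,b) is good: apply p to (a,a,a) and each of the four triples. If b ∈ Y, then (b,e) is good: apply p to each of the four triples and (e,e,e).

We next find a good pair (u,e) and a binary relation W that contains (u,u), (e,e) and (u,e), and in which (x,y) ∈ W and y ∈ Y imply x ∈ Y.

- Suppose R has no triple (x,y,z) with x,y ∈ Y and z ∉ Y. Take u = a and W = {(x,y) : (y,y,x) ∈ R}.
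- Suppose (x₀,y₀,z₀) is such a triple. Take W = {(x,z) : (x,y,z) ∈ R for some y ∈ Y}. It contains (a,a) and (e,e), hence (b,b) for all b ∈ B. It also contains (x₀,z₀). The pair (a,z₀) is good, so minimality gives e = p(a,z₀) for some p. Take u = p(a,x₀), which lies in Y.

The relation ∃x′ (W(x,x′) ∧ R(x′,y,z)) now gives a Horn gadget, a contradiction. ∎

A *type* is a triple (B,S,a) of domains S ⊊ B and an element a ∈ S. A *gate* for this type, with *inputs* of types (Bᵢ,Sᵢ,aᵢ), is a relation R ⊆ B × B₁ × … × Bₘ satisfying:

- **(G1)** (a,a₁,…,aₘ) ∈ R.
- **(G2)** A tuple of R whose i-th input lies in Sᵢ for every i has its first entry in S.
- **(G3)** Every c ∈ B is the first entry of a tuple of R. For each i, that tuple can be chosen with i-th input aᵢ.

So the inputs jointly constrain the first entry, while no single input does. Let 𝒯₀ be the set of all types. Let 𝒯ⱼ₊₁ be the set of types that have a gate with input types in 𝒯ⱼ.

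**Lemma 5.3.** *There is a G such that 𝒯_G is empty.*

*Proof.* The sets 𝒯ⱼ decrease. Suppose they stabilize at a nonempty set. Choose for each of its types a gate with inputs in that set, and unfold these gates from one type. We get a finitely branching tree whose nodes v have types (B_v,S_v,a_v), relations R_v, and one child per input. Fix b ∈ B_root ∖ S_root.

**A minimal subtree.** Let T be a subtree containing the root. For v ∈ T of depth d, put U_d(v) = {a_v}. For v of smaller depth, let U_d(v) be the set of first entries of those tuples of R_v whose entry at each child w ∈ T lies in U_d(w).

By (G1), U_d(v) contains a_v and grows with d. Its limit U(v) is a domain, and the limits satisfy the same recursion.

Call T *sufficient* if b ∉ U(root). The whole tree is sufficient by (G2). Each U_d depends on only finitely many nodes, so the intersection of a chain of sufficient subtrees is sufficient. Fix a minimal sufficient T.

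**Fault paths.** A *fault path* is a path v₀,v₁,… down from the root of T, with values cᵢ ∉ U(vᵢ) and c₀ = b. At each step, some tuple of the relation at vᵢ must have first entry cᵢ, entry cᵢ₊₁ at vᵢ₊₁, and an entry in U(w) at every other child w ∈ T.

Every v ∈ T is reached by a fault path. This is clear for the root. For any other v, deleting its subtree puts b into the set at the root, and changes the sets only at ancestors of v. The witnessing tuples give values along the path to v. None of them lies in the original set U, since that would imply b ∈ U(root).

In particular U(v) ≠ B_v. By (G3), every node of T then has at least two children in T. Hence T has uncountably many infinite branches, and by König's lemma each carries a fault path.

**Two branches.** Colour a pair (v,c) by the type of v, the set U(v), and c. On each branch choose a fault path, and on that path choose a pair whose colour recurs infinitely often. There are only countably many pairs, so two branches have the same chosen pair (x,c). They split into sibling nodes q and q′.

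The tuple used by the first fault path gives q′ a value in U(q′), and the second similarly gives q a value in U(q). Choose d such that these values lie in U_d(q′) and U_d(q). Beyond depth d, choose y on the first branch and z on the second, at which the respective fault paths repeat the colour of (x,c). Put Y = U(x) = U(y) = U(z) and a = a_x = a_y = a_z.

Take the conjunction of the relations R_v along the paths from x to y and z, excluding y and z. Confine each child w ∈ T off these paths to U(w), and project onto (x,y,z). The result is sound for Y and contains (a,a,a).

It also contains (c,c,a). To see this, follow the first fault path to y. From q′, descend towards z through the sets U_d until depth d, and use the tuples of (G1) from there on. By symmetry it contains (c,a,c). This contradicts Lemma 5.2. ∎

### 5.2 Patterns and Width

An *instance* has finitely many variables v, each with a domain A_v, and finitely many constraints. A constraint is a tuple of variables, possibly with repetitions, together with a relation. Arities are unbounded and may be zero. We write I[D] for the instance I with some domains replaced by smaller ones D_v, and I[α] when these are the singletons given by an assignment α.

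A *pattern* over I is an instance with a map to the variables of I that preserves domains and constraints. With a tuple of distinct variables chosen as *terminals*, it *defines* the projection of its solution set onto them.

Order the positions of each constraint, join them into a path, and join each position to the variable occupying it. The *width* of an instance is the largest pathwidth of this graph over all choices of orders. The following properties are immediate.

- Deleting constraints or positions does not increase width.
- Identifying a set of variables with one another increases width by at most one.
- A single constraint on distinct variables has width at most 1.
- A *chain* has width at most 3. In a chain, consecutive constraints share one variable and there are no other repetitions.

An instance is *k-consistent* if every pattern over it of width at most k is satisfiable.

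**Lemma 5.4.** *Let P have width at most k. Replace each of its constraints by an instance of width at most ℓ, gluing the terminals to the variables of the constraint. The result has width less than (k+2)(ℓ+1).*

*Proof.* Fix orders for the result. For each constraint C of P, take a path decomposition Z₁,Z₂,… of its replacement. For each position p of C, choose a bag Z_{n(p)} containing the corresponding terminal, and order the positions by n(p).

Take a path decomposition of the resulting graph of P, and replace each position p by Z_{n(p)}. For consecutive positions p and p′, pick a bag that contained both. After it, insert one copy of that bag for each n with n(p) < n < n(p′), enlarged by Zₙ. Treat the bags before the first position and after the last in the same way. Nullary constraints contribute separate components.

Every edge is covered. The bags containing a given vertex are consecutive, because the positions of C form a path and each is adjacent to its variable. ∎

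Call M *ℓ-derived* from I if there is a map from the variables of M to those of I with the following property. Every domain and constraint relation of M contains a relation defined by a pattern over I of width at most ℓ, with terminals over the corresponding variables. Treating domains as unary constraints, Lemma 5.4 gives:

> (∗) For all k and ℓ there is a K such that every instance ℓ-derived from a K-consistent instance is k-consistent.

### 5.3 Induction on the Domain Size

**Proposition 5.5.** *For every s there is an N_s such that every N_s-consistent instance with domains of size at most s is satisfiable.*

For s = 1 take N₁ = 1. Assume the proposition for s−1. The next three lemmas prove it for s.

**Lemma 5.6.** *For every k there is a K with the following property. If I is K-consistent and the variables in a set X have domains of size less than s, then I[α] is k-consistent for some assignment α on X.*

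*Proof.* Each pattern of width at most k defines a constraint on X, if we take all its variables over X as terminals. Suppose every assignment violates one of these constraints, and keep one for each assignment. This gives an unsatisfiable instance on X that is k-derived from I. For large K it is N_{s−1}-consistent by (∗), a contradiction. ∎

A *tree instance* has a tree as its incidence graph and repeats no variable within a constraint. It is *reduced* if it is satisfiable and every value of every domain occurs in a solution.

**Lemma 5.7.** *There are L and L′ such that every unsatisfiable, L-consistent instance M with domains of size at most s yields a reduced tree instance J with these properties.*

1. *J is L′-derived from M, and each domain of J is contained in the corresponding domain of M.*
2. *Some variables y of J carry a pattern P_y over M of width at most L. It has one terminal, corresponding to y, and defines a set Y_y.*
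3. *J becomes unsatisfiable when each such y is confined to Y_y.*

*Proof.* Choose L so that the width of a pattern of width at most N_{s−1} stays at most L after two changes: adding positions with fresh variables to its constraints, and identifying some of those variables into one. Lemma 5.4 allows this.

Restrict the domains of M in rounds. In each round, consider every variable x not yet restricted. Suppose some pattern P_x of width at most L over the current instance, with one terminal over x, defines a set Y_x ⊊ A_x. Then restrict x to Y_x. Call x *early* if this happens in the first round and *late* if it happens afterwards. Let X be the final set of restricted variables.

**Claim.** Some pattern P₀ over M[Y] of width at most L is unsatisfiable.

Suppose not. Let M_X be the instance obtained from M[Y] by projecting each constraint onto its positions in X. It is N_{s−1}-consistent, hence satisfiable. For v ∈ X, let E_v be the set of values of v in its solutions. For x ∉ X, put E_x = A_x.

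Now fix a constraint C, a position of C occupied by some x ∉ X, and a value c ∈ A_x. Add to M_X the projection of those tuples of C that have c in that position. A pattern over this enlarged instance lifts to a pattern over M[Y]: restore the missing positions, and identify the copies of the chosen position into one terminal. Since x was never restricted, that terminal can take the value c. So the enlarged instance is N_{s−1}-consistent and has a solution too.

It follows that every constraint, restricted to the sets E_v, is nonempty and projects onto E_v at each position holding v. Apply an idempotent totally symmetric polymorphism f of large arity to all its tuples. This shows that v ↦ f(E_v) solves M, a contradiction. The claim is proved.

**The tree.** Regard P₀ and the P_x as patterns over M, with the original domains. The *inputs* of P₀ are its variables over X. The inputs of P_x are its variables over those restricted in rounds before x.

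Begin J with the relation defined by P₀ on its inputs. To each variable over a late x, attach the relation defined by P_x on its terminal and inputs, using fresh variables for the inputs. Continue until the remaining inputs lie over early variables. These inputs carry the patterns required in item 2. Induction on rounds gives item 3.

The top relation is nonempty because M is L-consistent. Each attached relation projects onto A_x because x is not early. So J is satisfiable, and the values that a variable takes in solutions are defined by the chain from the top constraint to that variable. Make these sets the domains of J. Lemma 5.4 then gives L′. ∎

A *configuration of rank j* consists of a reduced tree instance J with domains of size at most s, a set F of its variables, and domains D_y ⊆ S_y ⊊ A_y for y ∈ F. We require that J[S] be unsatisfiable, and that (A_y,S_y,a) ∈ 𝒯ⱼ for every y ∈ F and a ∈ D_y. The configuration is *k-consistent* if J[D] is.

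**Lemma 5.8.** *For every k there is a K such that a K-consistent configuration of rank j yields a k-consistent configuration of rank j+1.*

*Proof.* We call an instance *highly consistent* if its degree of consistency tends to infinity with K, uniformly in the configuration.

**Fixing values.** By Lemma 5.6, choose α(y) ∈ D_y for y ∈ F such that J[α] is highly consistent. Call a variable x *free* if, for each y ∈ F and c ∈ A_x, the instance J has a solution with x = c and y = α(y). No variable of F is free.

If x is not free, then a single condition y = α(y) confines it to a proper subset of A_x. As J is a reduced tree instance, the chain from y to x defines this subset. By (∗), we can restrict all non-free variables in this way and remain highly consistent. A second use of Lemma 5.6 extends α to an assignment β on all non-free variables, with J[β] highly consistent.

**Zones.** Delete the free variables from the incidence tree, and call the resulting components *zones*. Let M be the instance on the free variables with one constraint per zone, namely the relation that the zone defines in J[S] on its adjacent free variables. Then M is unsatisfiable. Define M^β in the same way from J[β]. Its relations are contained in those of M.

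We check that M^β, and hence M, is highly consistent. Take a pattern P over M^β. Replace each zone constraint by the constraints of that zone, with the values of β substituted.

Each connected component of the result contains at most one constraint from each replaced constraint of P. Indeed, two constraints of a zone are joined in J through non-free variables. Since J is a tree, they cannot also be joined through free variables.

Each component therefore arises from P by deleting constraints and positions, and has width at most that of P. Restoring the non-free positions gives a pattern over J[β], whose width is bounded in terms of that of P by Lemma 5.4. This proves the assertion.

**The new configuration.** Apply Lemma 5.7 to M, obtaining J′ with domains A′_y and patterns P_y defining sets Y_y. Let U_y ⊆ Y_y be the set defined by P_y over M^β. Let F′ consist of the variables y that carry a pattern and satisfy A′_y ⊈ Y_y. Put

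S′_y = Y_y ∩ A′_y and D′_y = U_y ∩ A′_y.

Then J′[S′] is unsatisfiable. The instance J′[D′] is derived from M^β with bounded width, so it is highly consistent.

It remains to check the types. Let y ∈ F′ correspond to the free variable x, and let a ∈ D′_y. Expand the zone constraints in P_y to obtain a pattern over J. Let R be the relation it defines on its terminal and all its copies of variables z ∈ F, with the terminal confined to A′_y. Give each copy of z the type (A_z,S_z,α(z)), which lies in 𝒯ⱼ.

Then R is a gate for (A′_y,S′_y,a). Condition (G1) holds because a ∈ U_y, and (G2) holds by the definition of Y_y. For (G3), let c ∈ A′_y. Since x is free, for each z ∈ F there is a solution of J with x = c and z = α(z). This solution pulls back to the pattern. Thus (A′_y,S′_y,a) ∈ 𝒯ⱼ₊₁. ∎

*Proof of Proposition 5.5.* Suppose there are unsatisfiable instances, with domains of size at most s, of arbitrarily high consistency. Lemma 5.7 and (∗) turn them into configurations of rank 0 and arbitrarily high consistency: take D_y = S_y = Y_y ∩ A_y, and discard the variables for which this is all of A_y.

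Apply Lemma 5.8 G times, with G from Lemma 5.3. We obtain a 0-consistent configuration of rank G. Its sets D_y are nonempty and 𝒯_G is empty, so F is empty. Then J[S] = J is both reduced and unsatisfiable, which is impossible. ∎

*Proof of Theorem 5.1.* By Proposition 5.5, every no-instance of CSP(𝔸) has an unsatisfiable pattern of width at most N_{|A|}. In a path decomposition of its graph, replace each position by all variables of its constraint. The arities of 𝔸 are bounded, so this gives an ordinary path decomposition of bounded width. Fact 4 applies. ∎

## 6 The Classification and Its Applications

**Theorem 6.1.** *Let 𝒬 be defined by frontier-guarded TGDs and a BCQ. Then one of the following holds, and an algorithm given the TGDs, the BCQ and the schema selects one that does.*

1. *𝒬 is definable in linear Datalog and belongs to L.*
2. *𝒬 is definable in linear Datalog and is NL-complete.*
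3. *𝒬 is PTIME-complete.*

*Proof.* The query is in PTIME by Fact 2. Compute the cores of Theorem 4.1.

Suppose some 𝔸ᵢ has a Horn gadget. The structure with relations H, {u} and {e} is homomorphically equivalent to the Boolean structure with relations y ∧ z → x, {1} and {0}. One map is 1 ↦ u, 0 ↦ e, and the other is the indicator of Y. The CSP of this Boolean structure is PTIME-complete. Fact 3 and Theorem 4.1(b) give case 3.

Otherwise, Theorem 5.1 gives a linear program for the complement of each CSP(𝔸ᵢ). We run it on I(D) by replacing variables with k-tuples over the active domain, labels with their atoms, and Eⱼ with equalities outside slot j. The conjunction of these programs is again linear: add the goal of each program to the bodies of those rules of the next that have no derived atom. By Theorem 4.1(a), the result defines 𝒬. Fact 5 gives case 1 if every 𝔸ᵢ has a Hagemann–Mitschke chain, and case 2 otherwise.

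Both tests are finite searches. Invariance of a relation with n tuples can be checked on n-ary operations, and there are only finitely many ternary operations. ∎

All three cases occur. Undirected reachability, directed reachability and monotone circuit evaluation are each defined by guarded rules.

### 6.1 Description Logics and Monadic Datalog

Ontologies in ELI, which is EL with inverse roles, translate into guarded TGDs. Monadic Datalog programs are frontier-guarded. Theorem 6.1 therefore classifies every Boolean query in these languages. In particular, unless NL = PTIME, such a query is in NL exactly when it has a linear Datalog rewriting, and this property is decidable.

### 6.2 Weak Guards as a Target Language

**Corollary 6.2.**

*(a) Every homomorphism-closed ontology-mediated query of data complexity EXPTIME, in any ontology language, can be rewritten using weakly guarded TGDs.*

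*(b) Every problem in EXPTIME is polynomial-time Turing equivalent to a query defined by weakly guarded TGDs.*

*Proof.* Part (a) restates Theorem 3.1. For (b), every decision problem is polynomial-time Turing equivalent to the CSP of a possibly infinite structure with a finite signature [7]. The complement of that CSP is closed under homomorphisms, so Theorem 3.1 applies. ∎

Weak guards thus admit no analogue of Theorem 6.1.

## 7 Conclusions and Related Work

The two languages of [10] behave very differently on individual queries. Guards permit three levels of complexity, and the level of a given query can be computed. Weak guards express everything that closure under homomorphisms and their worst-case bound allow.

Theorem 3.1 removes the assumptions on the input from the capturing result of Gottlob, Rudolph and Šimkus [20], without adding negation. Rudolph and Thomazo [28] characterized unrestricted TGDs. Bourgaux et al. [8] captured the decidable homomorphism-closed queries by rules with a terminating chase. The idea of branching over orders and completions of the input comes from [8]. The encoding of configurations by nulls follows [10].

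The closest predecessor of Theorem 6.1 is the classification for EL by Lutz and Sabellek [25]. Relating queries to templates goes back to [6, 18], and the template of Section 4.1 adapts the duals of regular families of trees [17]. The names of Section 4.2 are a variant of the truncated terms used for finite controllability [4, 27]. Losing one level of precision at each step of the lifting is an idea also used in [19].

Linear Datalog definability was previously established for majority polymorphisms [15] and for near-unanimity polymorphisms [5], and tree obstructions of bounded pathwidth were studied in [12]. Trading domain size against degree of consistency, as in Section 5, is in the spirit of [5, 15].

Some questions are not settled here. The cases of Theorem 6.1 are mutually exclusive only if L ≠ NL ≠ PTIME, and we have not subdivided the first case. We have not treated equality-generating dependencies. Nor do we know whether some rule language captures the homomorphism-closed queries in PTIME; see [23] for the role of the chase in this question.

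## References

1. J. Arpasi, B. Bednarczyk, M. Ortiz. A Horn extension of DL-Lite with NL data complexity. arXiv:2605.13367, 2026.
2. J.-F. Baget, M. Leclère, M.-L. Mugnier, E. Salvat. On rules with existential variables: Walking the decidability line. *Artif. Intell.*, 2011.
3. V. Bárány, M. Benedikt, B. ten Cate. Some model theory of guarded negation. *J. Symb. Log.*, 2018.
4. V. Bárány, G. Gottlob, M. Otto. Querying the guarded fragment. *LMCS*, 2014.
5. L. Barto, M. Kozik, R. Willard. Near unanimity constraints have bounded pathwidth duality. *LICS*, 2012.
6. M. Bienvenu, B. ten Cate, C. Lutz, F. Wolter. Ontology-based data access: A study through disjunctive Datalog, CSP, and MMSNP. *ACM TODS*, 2014.
7. M. Bodirsky, M. Grohe. Non-dichotomies in constraint satisfaction complexity. *ICALP*, 2008.
8. C. Bourgaux, D. Carral, M. Krötzsch, S. Rudolph, M. Thomazo. Capturing homomorphism-closed decidable queries with existential rules. *KR*, 2021.
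9. A. Bulatov, P. Jeavons, A. Krokhin. Classifying the complexity of constraints using finite algebras. *SIAM J. Comput.*, 2005.
10. A. Calì, G. Gottlob, M. Kifer. Taming the infinite chase: Query answering under expressive relational constraints. *JAIR* 48, 2013.
11. D. Carral, C. Gruson, Q. Manière. A general sufficient condition for rewriting Horn-ALCHI atomic queries into GQL. arXiv:2608.04945, 2026.
12. C. Carvalho, V. Dalmau, A. Krokhin. CSP duality and trees of bounded pathwidth. *Theor. Comput. Sci.*, 2010.
13. A. Chandra, D. Kozen, L. Stockmeyer. Alternation. *J. ACM*, 1981.
14. V. Dalmau. Linear Datalog and bounded path duality of relational structures. *LMCS*, 2005.
15. V. Dalmau, A. Krokhin. Majority constraints have bounded pathwidth duality. *Eur. J. Combin.*, 2008.
16. L. Egri, B. Larose, P. Tesson. Symmetric Datalog and constraint satisfaction problems in logspace. *LICS*, 2007.
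17. P. L. Erdős, D. Pálvölgyi, C. Tardif, G. Tardos. Regular families of forests, antichains and duality pairs of relational structures. *Combinatorica*, 2017.
18. T. Feder, M. Vardi. The computational structure of monotone monadic SNP and constraint satisfaction. *SIAM J. Comput.*, 1998.
19. T. Gogacz, J. Marcinkowski. Converging to the chase: A tool for finite controllability. *JCSS*, 2017.
20. G. Gottlob, S. Rudolph, M. Šimkus. Expressiveness of guarded existential rule languages. *PODS*, 2014.
21. D. Hobby, R. McKenzie. *The Structure of Finite Algebras*. AMS, 1988.
22. A. Kazda. n-permutability and linear Datalog implies symmetric Datalog. *LMCS*, 2018.
23. M. Krötzsch, M. Marx, S. Rudolph. The power of the terminating chase. *ICDT*, 2019.
24. B. Larose, P. Tesson. Universal algebra and hardness results for constraint satisfaction problems. *Theor. Comput. Sci.*, 2009.
25. C. Lutz, L. Sabellek. A complete classification of the complexity and rewritability of ontology-mediated queries based on the description logic EL. *Artif. Intell.*, 2022.
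26. O. Reingold. Undirected connectivity in log-space. *J. ACM*, 2008.
27. R. Rosati. On the finite controllability of conjunctive query answering in databases under open-world assumption. *JCSS*, 2011.
28. S. Rudolph, M. Thomazo. Characterization of the expressivity of existential rule queries. *IJCAI*, 2015.
29. J. Thatcher, J. Wright. Generalized finite automata theory with an application to a decision problem of second-order logic. *Math. Syst. Theory*, 1968.
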